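\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\MM}{\mathfrak M}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
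\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sn}[1]{\|#1\|_{\mathrm S}}
\allowdisplaybreaks[1]
\title[]{Every element of a stable $C^*$-algebra is a commutator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every element $T$ of a stable $C^*$-algebra is a single commutator $[A,B]$ within the algebra, with $\|A\|\|B\|$ arbitrarily close to the trivial lower bound $\|T\|/2$. Among $\sigma$-unital $C^*$-algebras, this property characterizes stability. We also solve the Pearcy--Topping problem for the compact operators on $\ell_p$, $L_p$ $(1\leq p<\infty)$, $c_0$ and $C[0,1]$. On all of these algebras, every nonzero multilinear polynomial is in fact surjective.
\end{abstract}
\maketitle

\section{Introduction}

Write $\KK(\cX)$ for the compact operators on a complex Banach space $\cX$, and put $\KK=\KK(\ell_2)$. A $C^*$-algebra $\cA$ is \emph{stable} if $\cA\cong\KK\otimes\cA$. We are interested in Banach algebras all of whose elements are commutators $[A,B]=AB-BA$. Such an algebra has no nonzero bounded trace. By the Wintner--Wielandt theorem, it has no nonzero unital quotient either; this obstruction accounts for all the exceptions in the theorem of Brown and Pearcy \cite{BP} on bounded operators. Stable algebras are free of both obstructions, and $\KK$ is the simplest of them.

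Pearcy and Topping \cite{PT} asked in 1971 whether every element of $\KK$ is a commutator in $\KK$. Anderson \cite{Anderson} settled the case of operators with an infinite-dimensional reducing null space. The full question was answered affirmatively only recently, by Liu \cite{Liu}. That proof combines Anderson's construction with the dimension-free matrix bound of Shen, Wang and Zhi \cite{SWZ}, and gives $\|A\|\|B\|\leq c\|T\|$ with a large universal constant. Liu and Yang \cite{LY} then solved the corresponding problem for Schatten ideals, obtaining $c=6$ when $T$ lies in such an ideal.

For an arbitrary stable $C^*$-algebra, Fack \cite{Fack} proved that each element is a finite sum of commutators. Cui and Ma \cite{CM} have obtained single commutators in large classes of simple unital algebras of real rank zero. The single-commutator arguments of \cite{Liu,LY,CM} cut the element into corners and separate spectra. They are not available in a general stable algebra, which may have no nonzero projection.

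We prove that one commutator always suffices. The construction gives the best possible norm bound, and this bound in turn detects stability.

\begin{theorem}\label{thm:main}
Let $\cA$ be a stable $C^*$-algebra. For every $T\in\cA$ and $\eps>0$, there are $A,B\in\cA$ with
\begin{equation}\label{eq:main}
T=[A,B],\qquad \|A\|\,\|B\|\leq\Bigl(\frac12+\eps\Bigr)\|T\|.
\end{equation}
Conversely, a $\sigma$-unital $C^*$-algebra with this property is stable.
\end{theorem}

Since $\|[A,B]\|\leq2\|A\|\|B\|$, a $\sigma$-unital $C^*$-algebra is therefore stable exactly when
\[
\{[A,B]:\|A\|<1,\ \|B\|<1\}=\{T:\|T\|<2\}.
\]
The case $\cA=\KK$ gives a new solution of the Pearcy--Topping problem, independent of \cite{Anderson} and \cite{SWZ}. The case $\cA=C(\Omega,\KK)$ shows that the factors can be chosen continuously along any continuous family indexed by a compact Hausdorff space $\Omega$.

The method needs neither an involution nor the particular form of the commutator. A noncommutative polynomial is \emph{multilinear} if it has the form $\sum_{\pi\in S_n}c_\pi x_{\pi(1)}\cdots x_{\pi(n)}$ with $n\geq1$ and $c_\pi\in\C$.

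\begin{theorem}\label{thm:poly}
Let $\cA$ be one of the following algebras:
\begin{enumerate}
\item a stable $C^*$-algebra;
\item $\KK(\cX)$, where $\cX^*$ has the bounded approximation property and $\cX$ is isomorphic to $c_0(\cX)$ or to $\ell_p(\cX)$ for some $1<p<\infty$;
\item $\KK(\ell_1)$ or $\KK(L_1[0,1])$.
\end{enumerate}
Then every nonzero multilinear polynomial in $n$ variables maps $\cA^n$ onto $\cA$. In particular, every compact operator on $\ell_p$, $L_p[0,1]$ $(1\leq p<\infty)$, $c_0$ or $C[0,1]$ is a commutator of two compact operators.
\end{theorem}

The earlier results known to us on these non-Hilbertian spaces, such as \cite{Apostol,Dosev}, represent a general compact operator with bounded factors. Theorem~\ref{thm:poly} is also an infinite-dimensional form of the L'vov--Kaplansky conjecture, which asserts that the values of a multilinear polynomial on $M_n(\C)$ form a vector space; see \cite{ALK} for large $n$. Bre\v sar and Klep \cite{BK} showed that the values on $\KK$ \emph{span} $\KK$. Vitas \cite{Vitas} proved surjectivity on unital algebras with a surjective inner derivation, a class containing no nonzero Banach algebra.

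The idea of the proof is as follows. Multiplication by $z$ on an annulus is a bilateral block shift $N$. The Cauchy kernel solves $[N,Y]=E$, with $Y$ compact, for every matrix unit $E$ of a suitable basis. Conjugation by a slowly varying, unbounded diagonal matrix makes $N$ compact and keeps all these $Y$ compact. A similar conjugation, by a semigroup in a coefficient algebra, allows the scalar entries to be replaced by operators. Finally, any $T$ can be written as an operator matrix whose entries decay as fast as we wish, so the solutions can be summed.

Section~2 carries out the scalar construction. In Section~3 we insert operator coefficients and optimize the norms. Section~4 contains the converse implication and completes the proofs of both theorems.

\section{Preliminaries and the Cauchy-kernel construction}

Throughout, $\Lambda$ is a countably infinite set, and $(\sigma_m)_{m\in\Z}$ is a fixed strictly increasing sequence in $(0,1)$.

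\begin{definition}
For a complex matrix $X=(X_{\alpha\beta})_{\alpha,\beta\in\Lambda}$, put
\[
\sn X=\max\Bigl\{\sup_\alpha\sum_\beta|X_{\alpha\beta}|,\ \sup_\beta\sum_\alpha|X_{\alpha\beta}|\Bigr\}.
\]
Let $\MM$ be the Banach algebra of matrices with $\sn X<\infty$, and let $\MM_0$ be the closure of the finitely supported matrices. We write $E_{\alpha\beta}$ for the matrix units and $1_F$ for the coordinate projection associated with $F\subset\Lambda$.
\end{definition}

The space $\MM_0$ is an ideal of $\MM$. It contains every matrix with summable entries, and every matrix whose entries are dominated in modulus by those of a member of $\MM_0$. Also, $\sn{X\otimes Y}\leq\sn X\sn Y$. By Schur's test, $\sn X$ dominates the norm of $X$ on $c_0(\Lambda)$ and on each $\ell_p(\Lambda)$. We reserve $\|X\|$ for the norm on $\ell_2(\Lambda)$.

\begin{definition}
A \emph{grading} is a function $\deg:\Lambda\to\Z$. A matrix $X$ is \emph{homogeneous of degree $d$} if $X_{\alpha\beta}=0$ whenever $\deg\alpha-\deg\beta\ne d$. We write $Q_m$ for the coordinate projection associated with $\{\alpha:\deg\alpha=m\}$, and $\HH_m=Q_m\ell_2(\Lambda)$.
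\end{definition}

\begin{definition}
Let $f(x_1,\ldots,x_r,y)$ be multilinear, with $r\geq1$. A \emph{model} for $f$ consists of a graded set $\Lambda$, matrices $N_1,\ldots,N_r\in\MM$ of degree one, and matrices $Y^{\alpha\beta}\in\MM_0$ of degree $\deg\alpha-\deg\beta-r$, such that
\[
f(N_1,\ldots,N_r,Y^{\alpha\beta})=E_{\alpha\beta}\qquad(\alpha,\beta\in\Lambda).
\]
The model is \emph{compact} if $N_1,\ldots,N_r\in\MM_0$.
\end{definition}

We identify operators on $L_2([0,1]^r)$ with their matrices in the $r$-fold tensor product of the orthonormal Haar basis. Call a function \emph{elementary} if it has the form $\xi_1(s_1)\cdots\xi_r(s_r)$, where each $\xi_j$ has bounded variation. The next lemma rests on a standard estimate for Haar coefficients.

\begin{lemma}\label{lem:haar}
Let $\xi,\zeta$ be elementary. Multiplication by $\xi$ belongs to $\MM$. For $\phi\in L_1([-1,1]^r)$, the operator $K_\phi$ with kernel $\xi(s)\phi(s-s')\zeta(s')$ belongs to $\MM_0$, and
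\[
\sn{K_\phi}\leq C_{\xi,\zeta}\|\phi\|_1 .
\]
\end{lemma}

\begin{proof}
On $[0,1]$, put $\|F\|_{BV}=\|F\|_\infty+\operatorname{Var}F$. The Haar function $\psi_I$ of a dyadic interval $I$ satisfies
\[
|\ip F{\psi_I}|\leq\min\Bigl\{|I|^{-1/2}\int_I|F|,\ |I|^{1/2}\operatorname{Var}_IF\Bigr\}.
\]
Summing over the Haar basis, including the constant function, gives
\begin{equation}\label{eq:haar}
\sum_\psi|\ip F\psi|
\leq\|F\|_1+\sum_{j\geq0}\min\{2^{j/2}\|F\|_1,\,2^{-j/2}\|F\|_{BV}\}
\leq C\bigl(\|F\|_1\|F\|_{BV}\bigr)^{1/2}.
\end{equation}
Let $M_\xi$ be multiplication by $\xi$, and let $\tau_tF(s)=F(s-t)$, with $F$ extended by zero. Every Haar function satisfies $\|\psi\|_1\|\psi\|_{BV}\leq5$. For $r=1$, applying \eqref{eq:haar} to $\xi\psi$ and $\tau_t\psi$ bounds the column sums of $M_\xi$ and of $\tau_t$, uniformly in $t$. Their transposes are $M_\xi$ and $\tau_{-t}$, so the row sums are bounded too. Tensor products give the same conclusions for every $r$.

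The norm estimate now follows from the entrywise identity
\[
K_\phi=M_\xi\Bigl(\int\phi(t)\tau_t\,dt\Bigr)M_\zeta .
\]
If $\phi$ is a polynomial, then $K_\phi$ is a finite sum of rank-one operators built from elementary functions. By \eqref{eq:haar} its entries are summable. Since polynomials are dense in $L_1$, we get $K_\phi\in\MM_0$ for all $\phi$.
\end{proof}

For the commutator, the following construction is the classical device of dividing an integral kernel by $z-w$, familiar from Friedrichs' method of similar operators \cite[Chapter~XX]{DS}. To reduce a general $f$ to such a division, we use the standard generators of a noncommutative torus.

\begin{proposition}\label{prop:model}
Every nonzero multilinear $f(x_1,\ldots,x_r,y)$ has a model. For $f=xy-yx$, the model can be chosen so that $N$ is invertible in $\MM$, $\HH_0=L_2[0,1]$, and, if $o$ is the index of the constant function in $\HH_0$,
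\begin{equation}\label{eq:volterra}
Y^{oo}N|_{\HH_0}=-V,\qquad VF(s)=\int_0^sF(s')\,ds'.
\end{equation}
\end{proposition}

\begin{proof}
Let $q_{ij}$, $i<j$, be unimodular numbers to be chosen, and let $e_1,\ldots,e_r$ be the standard generators of $\Z^r$. On $\ell_2(\Z^r)$, define
\[
U_j\delta_m=\Bigl(\prod_{i<j}q_{ij}^{m_i}\Bigr)\delta_{m+e_j}.
\]
Then $U_jU_i=q_{ij}U_iU_j$ for $i<j$. Let $\Lambda$ index the basis $\delta_m\otimes\psi$ of $\ell_2(\Z^r)\otimes L_2([0,1]^r)$, graded by $m_1+\cdots+m_r$. Set
\[
N_j=U_j\otimes M_{\exp(-s_j)}.
\]
These matrices have degree one and are invertible in $\MM$ by Lemma~\ref{lem:haar}. They commute up to scalars, so the automorphisms $\Theta_j=\Ad N_j$ of $\MM$ commute.

Write $f=\sum c_{u,v}\,uyv$, where the word $uv$ is an arrangement of $x_1,\ldots,x_r$. Let $S(u)$ be the set of indices occurring in $u$. Let $q(uv)$ be the product of the $q_{ij}$ over those $i<j$ for which $x_j$ precedes $x_i$ in $uv$. Then
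\[
u(N)\,Y\,v(N)=q(uv)\Bigl(\prod_{j\in S(u)}\Theta_j\Bigr)(Y)\,N_1\cdots N_r .
\]
Consequently,
\begin{equation}\label{eq:symbol}
f(N_1,\ldots,N_r,Y)=\Phi(\Theta)(Y)\,N_1\cdots N_r,\qquad
\Phi(z)=\sum_{u,v}c_{u,v}\,q(uv)\prod_{j\in S(u)}z_j .
\end{equation}
A permutation is determined by its inversions. Hence distinct pairs $(u,v)$ give distinct monomials in the variables $q_{ij},z_j$, and we can choose the $q_{ij}$ so that $\Phi\neq0$.

The polynomial $\Phi$ has degree at most one in each variable. This implies that $1/\Phi$ is locally integrable on $\C^r$. Indeed, write $\Phi=z_r\Phi_1+\Phi_0$. Wherever $\Phi_1\ne0$, the area integral of $1/|\Phi|$ over $|z_r|\leq R$ is at most $2\pi R/|\Phi_1|$. The claim follows by induction on $r$, applied to $\Phi_1$, or to $\Phi_0$ if $\Phi_1$ is the zero polynomial.

Using normalized Haar measure on $\mathbb T^r$, we may therefore define
\[
\phi_n(t)=\int_{\mathbb T^r}\frac{\omega^{-n}\,d\omega}{\Phi(\omega_1e^{-t_1},\ldots,\omega_re^{-t_r})}
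\qquad(n\in\Z^r)
\]
for almost every $t\in[-1,1]^r$. The Riemann--Lebesgue lemma and dominated convergence give $\|\phi_n\|_1\to0$ as $|n|\to\infty$.

Fix $\alpha,\beta$. In the notation of Lemma~\ref{lem:haar}, there are elementary $\xi,\zeta$ such that
\[
E_{\alpha\beta}(N_1\cdots N_r)^{-1}=R_0\otimes K_1,
\]
where $R_0$ is a unimodular multiple of a matrix unit on $\ell_2(\Z^r)$. Put
\[
R_n=\Ad(U_1^{n_1}\cdots U_r^{n_r})(R_0),\qquad
Y^{\alpha\beta}=\sum_{n\in\Z^r}R_n\otimes K_{\phi_n}.
\]
The $R_n$ are unimodular multiples of matrix units lying in distinct rows and distinct columns, and they all have the same degree. By Lemma~\ref{lem:haar}, the series converges in $\MM_0$ to a matrix of degree $\deg\alpha-\deg\beta-r$. Moreover,
\[
\Theta_j(R_n\otimes K_\phi)=R_{n+e_j}\otimes K_{\exp(-t_j)\phi}.
\]
Thus applying $\Theta_j$ to the series amounts to multiplying the integrand of each $\phi_n$ by $\omega_je^{-t_j}$. Applying $\Phi(\Theta)$ cancels the denominator and leaves $\int\omega^{-n}d\omega=\delta_{n,0}$. Hence $\Phi(\Theta)(Y^{\alpha\beta})=R_0\otimes K_1$, and \eqref{eq:symbol} shows that we have a model.

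For $f=xy-yx$ we have $\Phi(z)=z-1$. Then $\phi_0(t)=-1$ for $t>0$ and $\phi_0(t)=0$ for $t<0$. The operator $Y^{oo}N|_{\HH_0}$ has kernel $\phi_0(s-s')$, which is \eqref{eq:volterra}.
\end{proof}

For $w:\Lambda\to(0,\infty)$, let $X^w$ be the matrix with entries $w(\alpha)X_{\alpha\beta}/w(\beta)$. No boundedness of $w$ or $1/w$ is assumed. Still, $(XY)^w=X^wY^w$ holds entrywise for $X,Y\in\MM$. The following lemma is the source of compactness.

\begin{lemma}\label{lem:weight}
Let $\Lambda$ be graded, let $N_1,\ldots,N_r\in\MM$ have degree one, and let $Y_1,Y_2,\ldots\in\MM_0$ be homogeneous. There is $w:\Lambda\to(0,\infty)$ such that all $N_i^w$ and all $Y_j^w$ belong to $\MM_0$.
\end{lemma}

\begin{proof}
Choose finite sets $F_1\subset F_2\subset\cdots$ with union $\Lambda$ such that
\begin{equation}\label{eq:exhaust}
\sn{Y_j(I-1_{F_k})}\leq2^{-k}\quad(j\leq k),\qquad
\sum_{\alpha\in F_k}\sum_{\beta\notin F_{k+1}}|(N_i)_{\alpha\beta}|\leq2^{-k}\quad(i\leq r).
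\end{equation}
Set
\[
\kappa(\alpha)=\min\{k:\alpha\in F_k\},\qquad
b_m=\min_{\alpha\in\Lambda}\bigl(\kappa(\alpha)+|m-\deg\alpha|\bigr).
\]
Then $b_m\geq1$, and $b_m\to\infty$ as $|m|\to\infty$ because each $F_k$ is finite. Define $(c_m)_{m\in\Z}$ by $c_0=1$ and $c_{m+1}=c_m/b_m$, and put
\[
w(\alpha)=c_m\,\kappa(\alpha)^{-\sigma_m}\qquad(\deg\alpha=m).
\]
If $\deg\beta=m$, then $b_{m+j}\leq\kappa(\beta)+|j|$. Hence, for $\deg\alpha=m+d$,
\begin{equation}\label{eq:ratio}
\frac{w(\alpha)}{w(\beta)}\leq\bigl(\kappa(\beta)+|d|\bigr)^{|d|}\kappa(\beta).
\end{equation}
By \eqref{eq:exhaust}, the part of $Y_j$ in the columns with $\kappa(\beta)=k$ has $\MM$-norm at most $2^{1-k}$ for $k>j$. The factor \eqref{eq:ratio} grows only polynomially in $k$. Summing over $k$ gives $Y_j^w\in\MM_0$.

Write $N_i=N'+N''$, where $N''$ retains the entries with $\kappa(\beta)\geq\kappa(\alpha)+2$. The moduli of the entries of $N''$ with $\kappa(\beta)=k+2$ have sum at most $2^{-k}$. By \eqref{eq:ratio}, the entries of $(N'')^w$ are summable. On the support of $N'$ we have $\kappa(\beta)\leq2\kappa(\alpha)$, so, with $m=\deg\beta$,
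\[
\frac{w(\alpha)}{w(\beta)}
=\frac{\kappa(\beta)^{\sigma_m}}{b_m\,\kappa(\alpha)^{\sigma_{m+1}}}
\leq\frac{2}{b_m\,\kappa(\beta)^{\sigma_{m+1}-\sigma_m}}=:h(\beta).
\]
The function $h$ vanishes at infinity on $\Lambda$: it is uniformly small for large $|m|$, and for each fixed $m$ it tends to zero as $\kappa(\beta)\to\infty$. Thus $(N')^w$ is dominated by $N_i\operatorname{diag}(h)\in\MM_0$.
\end{proof}

\begin{proposition}\label{prop:compact}
Every nonzero multilinear $f(x_1,\ldots,x_r,y)$ has a compact model.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:weight} to the model of Proposition~\ref{prop:model}. Each $E_{\alpha\beta}^w$ is a positive multiple of $E_{\alpha\beta}$, so it remains only to rescale the matrices $(Y^{\alpha\beta})^w$.
\end{proof}

\section{Operator Coefficients and Renorming}

We begin with a version of Sinclair's semigroup form of the Cohen factorization theorem \cite{Sinclair}. We include the argument to obtain the two-sided statement and the estimates needed here.

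\begin{lemma}\label{lem:semigroup}
Let $\cD$ be a Banach algebra with a two-sided approximate identity bounded by $K$. Let $T_k\in\cD$ satisfy $\sum_k\|T_k\|<\infty$, and let $\delta>0$. There are a bounded family $(H_s)_{0<s\leq2}$ in $\cD$ and elements $T_k'\in\cD$ such that
\[
H_sH_t=H_{s+t}\quad(s+t\leq2),\qquad T_k=H_1T_k'H_1,\qquad \sum_k\|T_k'-T_k\|\leq\delta .
\]
If $K=1$, then $\|H_s\|\leq1$ for all $s$.
\end{lemma}

\begin{proof}
In the unitization of $\cD$, we construct $L_0=0$ and $L_{n+1}=L_n+1-e_n$, with $e_n$ taken from the approximate identity. Suppose $L_n$ is given, and let $e$ run along the approximate identity. Since $[L_n,e]\to0$, the exponential series shows that
\[
\exp(s(L_n+1-e))-\exp(sL_n)\exp(s(1-e))\longrightarrow0
\]
uniformly for $|s|\leq2$, and likewise with the two factors reversed. Also, $\exp(s(1-e))D\to D$ and $D\exp(s(1-e))\to D$, uniformly for $|s|\leq2$ and for $D$ in any compact subset of $\cD$. This applies to the elements $\exp(-sL_n)-\exp(-sn)1$, $0\leq s\leq2$, and to each $T_k$. Using dominated convergence for the sum over $k$, we can therefore choose $e_n$ so that
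\begin{gather*}
\|\exp(-sL_{n+1})-\exp(-sL_n)\|\leq\exp(-sn)\bigl(\exp(s(1+K))-1\bigr)+2^{-n}\quad(0<s\leq2),\\
\sum_k\|\exp(L_{n+1})T_k\exp(L_{n+1})-\exp(L_n)T_k\exp(L_n)\|\leq2^{-n-1}\delta .
\end{gather*}
The sum over $n$ of the first bound is bounded uniformly for $0<s\leq2$. Set
\[
H_s=\lim_n\exp(-sL_n),\qquad T_k'=\lim_n\exp(L_n)T_k\exp(L_n).
\]
The scalar part of $\exp(-sL_n)$ tends to zero, so $H_s\in\cD$. The required identities pass to the limit. If $K=1$, then $\|n-L_n\|\leq n$, and hence $\|\exp(-sL_n)\|\leq1$.
\end{proof}

From now on, the symbol $\ell_p$ in a direct sum stands for either $\ell_p$ with $1\leq p<\infty$, or $c_0$. We consider two situations:
\begin{enumerate}
\item[(a)] $\cA=\KK(\ell_2(\Lambda))\otimes\cD$, where $\cD$ is a $C^*$-algebra. Here put $\nu(X)=\|X\|$.
\item[(b)] $\cA=\KK(\ell_p(\Lambda;\cY))$, where $\cD=\KK(\cY)$ has a bounded two-sided approximate identity. Here put $\nu(X)=\sn X$.
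\end{enumerate}
In both, an element $T\in\cA$ is determined by its entries $T_{\alpha\beta}\in\cD$. Passing fractional powers along a two-sided sequence, as we do next, has a precedent in Anderson's construction with operator entries \cite{Anderson}; see also \cite{LY}. Using one semigroup for all entries lets us keep $A_1,\ldots,A_r$ fixed.

\begin{proposition}\label{prop:coeff}
Fix a compact model for $f$ on $\Lambda$. In situation \textup{(a)} or \textup{(b)}, suppose $T\in\cA$ satisfies
\[
\mu:=\sum_{\alpha,\beta}\nu(Y^{\alpha\beta})\|T_{\alpha\beta}\|<\infty .
\]
Then $T=f(A_1,\ldots,A_r,B)$ for some $A_1,\ldots,A_r,B\in\cA$. In situation \textup{(a)}, given $\delta>0$, we can arrange that $\|A_l\|\leq\|N_l\|$ for all $l$ and $\|B\|\leq\mu+\delta$.
\end{proposition}

\begin{proof}
For a homogeneous $X\in\MM_0$ and a bounded sequence $(D_m)_{m\in\Z}$ in $\cD$, let $X\langle D_m\rangle$ be the matrix with entries $X_{\alpha\beta}D_{\deg\beta}$. It defines an element of $\cA$, and
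\begin{equation}\label{eq:tensor}
\|X\langle D_m\rangle\|\leq\nu(X)\sup_m\|D_m\|.
\end{equation}
By approximation, it suffices to check this for finitely supported $X$. In (a), the terms $XQ_m\otimes D_m$ have mutually orthogonal initial spaces and mutually orthogonal ranges. In (b), use Schur's test. If $X'$ has degree $d$, then
\begin{equation}\label{eq:product}
X\langle D_m\rangle\,X'\langle D_m'\rangle=(XX')\langle D_{m+d}D_m'\rangle .
\end{equation}

Applying Lemma~\ref{lem:semigroup} to the elements $\nu(Y^{\alpha\beta})T_{\alpha\beta}$ gives
\[
T_{\alpha\beta}=H_1T_{\alpha\beta}'H_1,\qquad
\sum_{\alpha,\beta}\nu(Y^{\alpha\beta})\|T_{\alpha\beta}'\|\leq\mu+\delta .
\]
In (a) we take $K=1$. For $\alpha,\beta$ with degrees $i,j$, put $d=i-j-r$, and define
\[
A_l=N_l\bigl\langle H_{\sigma_{m+1}-\sigma_m}\bigr\rangle,\qquad
B^{\alpha\beta}=Y^{\alpha\beta}\bigl\langle H_{1+\sigma_{m+d}-\sigma_i}\,T_{\alpha\beta}'\,H_{1+\sigma_j-\sigma_m}\bigr\rangle .
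\]
All subscripts of $H$ lie in $(0,2)$. Consider a monomial $uyv$ of $f$, where $v$ has length $k$. By \eqref{eq:product}, the element $u(A)B^{\alpha\beta}v(A)$ has scalar matrix $u(N)Y^{\alpha\beta}v(N)$ and coefficient sequence
\begin{multline*}
H_{\sigma_{m+d+r}-\sigma_{m+k+d}}\,H_{1+\sigma_{m+k+d}-\sigma_i}\,T_{\alpha\beta}'\,H_{1+\sigma_j-\sigma_{m+k}}\,H_{\sigma_{m+k}-\sigma_m}\\
=H_{1+\sigma_{m+i-j}-\sigma_i}\,T_{\alpha\beta}'\,H_{1+\sigma_j-\sigma_m},
\end{multline*}
where a factor $H_0$ is omitted. This sequence is the same for every monomial, and its value at $m=j$ is $T_{\alpha\beta}$. Therefore
\[
f(A_1,\ldots,A_r,B^{\alpha\beta})=E_{\alpha\beta}\otimes T_{\alpha\beta}.
\]
By \eqref{eq:tensor}, the series $B=\sum_{\alpha,\beta}B^{\alpha\beta}$ converges absolutely in $\cA$, and the stated bounds hold in (a). Since $f$ is linear and continuous in its last variable, $f(A_1,\ldots,A_r,B)$ has the same entries as $T$.
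\end{proof}

The summability hypothesis can be met by regrouping coordinates, in the spirit of Brown, Halmos and Pearcy \cite{BHP}. Let $P_n$ denote the projection onto the first $n$ coordinates. A bijection $\N\to\Lambda\times\N$ gives isometric identifications
\[
\KK\otimes\cD_0=\KK(\ell_2(\Lambda))\otimes(\KK\otimes\cD_0),\qquad
\ell_p(\cX)=\ell_p(\Lambda;\ell_p(\cX))
\]
for any $C^*$-algebra $\cD_0$ and any Banach space $\cX$.

\begin{lemma}\label{lem:regroup}
Let $T$ belong to $\KK\otimes\cD_0$ or to $\KK(\ell_p(\cX))$, and suppose that $P_nTP_n\to T$ in norm. Given $o\in\Lambda$, numbers $a_{\alpha\beta}\geq0$ and $\delta>0$, the bijection can be chosen so that
\[
\sum_{(\alpha,\beta)\ne(o,o)}a_{\alpha\beta}\|T_{\alpha\beta}\|\leq\delta .
\]
\end{lemma}

\begin{proof}
Identify $\Lambda$ with $\{1,2,\ldots\}$ so that $o=1$. For $n\geq2$, choose $d_n$ with
\[
\|T-P_{d_n}TP_{d_n}\|\sum_{\max\{\alpha,\beta\}=n}a_{\alpha\beta}\leq2^{-n}\delta .
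\]
Partition $\N$ into infinite sets $I_1,I_2,\ldots$ with $\min I_n>d_n$ for $n\geq2$, and map $I_n$ onto $\{n\}\times\N$. If $\max\{\alpha,\beta\}=n\geq2$, then $T_{\alpha\beta}$ is an entry of $T-P_{d_n}TP_{d_n}$. Now sum over $n$.
\end{proof}

The condition $P_nTP_n\to T$ is automatic in $\KK\otimes\cD_0$. It is also automatic for compact operators on $c_0(\cX)$ and on $\ell_p(\cX)$ with $1<p<\infty$, because $P_n\to I$ and $P_n^*\to I$ strongly. For $p=1$, the coordinates must be adapted to $T$; compare \cite{Dosev}.

\begin{lemma}\label{lem:one}
Let $\cX=\ell_1$ or $L_1[0,1]$, and let $T\in\KK(\cX)$. There is an isomorphism of $\cX$ onto $\ell_1(\cX)$ under which $P_nTP_n\to T$ in norm.
\end{lemma}

\begin{proof}
Write $\cX=L_1(\Omega)$. Call a set \emph{large} if it is infinite in the first case, or has positive measure in the second. Choose disjoint large sets $\Omega_n$. The image under $T^*$ of the unit ball is relatively compact in $L_\infty(\Omega)$. Using a finite net, we find a large subset of $\Omega_n$ on which every function in this image has essential oscillation at most $1/n$. Split that subset into large sets $\Omega_n',\Omega_n''$. Let $J_n',J_n''$ be integral-preserving isometries of $\cX$ onto $L_1(\Omega_n')$ and $L_1(\Omega_n'')$.

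The map $u_n=(J_n'-J_n'')/2$ is an isometry whose values have integral zero, so $\|Tu_n\|\leq1/n$. The isometry $u:\ell_1(\cX)\to\cX$, $(x_n)\mapsto\sum_nu_nx_n$, has the bounded left inverse $g\mapsto(2(J_n')^{-1}(g|_{\Omega_n'}))_n$. Thus $\cX=\cY\dotplus\ran u$ for a closed subspace $\cY$, and
\[
\cY\dotplus u_1\cX\cong\cY\oplus\cX\cong\cY\oplus\ell_1(\cX)\cong\cX .
\]
Use $\cY\dotplus u_1\cX$ as the first coordinate and $u_n\cX$ as the $n$th, for $n\geq2$. Then $\|T(I-P_n)\|\leq C\sup_{k>n}\|Tu_k\|\to0$, while $(I-P_n)T\to0$ by compactness.
\end{proof}

These results already suffice for Theorem~\ref{thm:poly}. For the constant in \eqref{eq:main}, we need a model in which one matrix unit is represented almost optimally. The new norms below are variants of the series used by Rota \cite{Rota}.

\begin{proposition}\label{prop:sharp}
For every $\eps>0$, the polynomial $xy-yx$ has a compact model with an index $o$ such that
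\[
\|N\|\,\|Y^{oo}\|<\frac12+\eps .
\]
\end{proposition}

\begin{proof}
Fix $1<\rho<1+2\eps$, and choose $0<R<1$ and $\tau>0$ with $R^{-1}+\tau<\rho$.

\emph{Step 1: an enlarged model.}
For $k\geq2$, let $\gamma(z)=\sum_{j<k}g_jz^j$ be the corresponding partial sum of
\[
\frac1{2z}\log\frac{1+z}{1-z}=1+\frac{z^2}3+\frac{z^4}5+\cdots .
\]
On $\C^k$, with basis $u_0,\ldots,u_{k-1}$, let $J$ be the nilpotent shift $u_j\mapsto u_{j+1}$. Let $g$ be the functional with $g(u_j)=g_j$, and let $\Pi=g(\cdot)u_0$, a rank-one idempotent.

Denote the commutator model of Proposition~\ref{prop:model} by $(\Lambda_0,N_0,Y_0^{\alpha\beta})$. Grade $\Lambda=\{0,\ldots,k-1\}\times\Lambda_0$ by $\deg(j,\alpha)=\deg\alpha$. Then $N=I\otimes N_0$ and the matrices $E_{ij}\otimes Y_0^{\alpha\beta}$ form a model. Put
\[
P=\Pi\otimes E_{oo},\qquad X=2\Pi\otimes Y_0^{oo}-J\otimes N_0^{-1},\qquad W=-XN|_{\HH_0}.
\]
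The matrix $X$ has degree $-1$, and $[N,X]=2P$. By \eqref{eq:volterra}, $W=J\otimes I+2\Pi\otimes V$ on $L_2([0,1];\C^k)$.

For small $z$, solve $(I-zW)F=u_0\otimes1$, and set $y(s)=\int_0^sg(F)$. Then $(I-zJ)F(s)=(1+2zy(s))u_0$, so $y'=\gamma(z)(1+2zy)$ and $y(0)=0$. It follows that
\begin{equation}\label{eq:transfer}
G(z):=\sum_{n\geq0}z^n\Tr(PW^n)=y(1)=\frac{\exp(2z\gamma(z))-1}{2z}.
\end{equation}
In particular, $G(z)=1+z+O(z^2)$, and $G(z)\to(1-z)^{-1}$ locally uniformly in the unit disc as $k\to\infty$.

For the auxiliary grading $(j,\alpha)\mapsto2j+\deg\alpha$, both $N$ and $J\otimes N_0^{-1}$ have degree one, and each $E_{ij}\otimes Y_0^{\alpha\beta}$ is homogeneous. Apply Lemma~\ref{lem:weight} to these matrices with that grading. Conjugate by the resulting $w$, keep the names $N,X,P,W$, and return to the original grading. After rescaling the solutions, we have a compact model, and also $X\in\MM_0$. The relation $[N,X]=2P$ persists, and $P$ is a finitely supported rank-one idempotent with $P=Q_0PQ_0$. The numbers $\Tr(PW^n)$ are unchanged.

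Now $N$ and $X$ are bilateral block shifts whose block norms tend to zero, so they are quasinilpotent. They commute on $\HH_m$ for $m\ne0$. Hence $(XN)^n=X^nN^n$ on $\HH_0$, and $W$ is quasinilpotent. Thus $\Tr(P(I-zW)^{-1})$ equals the right side of \eqref{eq:transfer} for every $z\in\C$.

\emph{Step 2: a new norm on $\HH_0$.}
Let $e$ span $\ran P$, and put $\mathcal L=\HH_0\cap\ker P$. Relative to $\HH_0=\C e\dotplus\mathcal L$,
\[
-XN=W=\begin{pmatrix}1&c\\b&D\end{pmatrix},\qquad
-NX=W-2P=\begin{pmatrix}-1&c\\b&D\end{pmatrix}.
\]
For large $k$, the upper left entry $G(z)$ of $(I-zW)^{-1}$ has no zero in $|z|\leq R$. By the Schur complement formula, $I-zD$ is invertible there, and
\[
z^2c(I-zD)^{-1}b=1-z-\frac1{G(z)}.
\]
So $D$ has spectral radius less than $R^{-1}$. The right side tends to zero uniformly on $|z|=R$ as $k\to\infty$. By Parseval's identity, we can fix $k$ such that
\[
\sum_{n\geq0}R^{2n}|cD^nb|^2<\tau^4 .
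\]
For $\eta>0$, the quadratic form
\[
q_0(\lambda e+x)=|\lambda|^2+\sum_{n\geq0}R^{2n}\bigl(\tau^{-2}|cD^nx|^2+\eta\|D^nx\|^2\bigr)\qquad(x\in\mathcal L)
\]
defines an equivalent Hilbert norm on $\HH_0$, for which $P$ is an orthogonal projection. We have $q_0(Dx)\leq R^{-2}q_0(x)$ and $|cx|^2\leq\tau^2q_0(x)$. For small $\eta$, also $q_0(b)\leq\tau^2$. In this norm, both $XN$ and $NX$ have norm at most $R^{-1}+\tau<\rho$ on $\HH_0$.

\emph{Step 3: the other levels.}
Let $N_+,X_+$ be the compressions of $N,X$ to $\bigoplus_{m\geq1}\HH_m$. On each $\HH_m$, a word of length $n$ in $N_+,X_+$ either vanishes or equals $X^aN^{n-a}$ for some $a$. Indeed, if all intermediate levels are positive, replacing $NX$ by $XN$ preserves the product and keeps them positive. Words are homogeneous, and $N,X$ are quasinilpotent, so the norm of every word of length $n$ is at most $C2^{-n}$. Therefore
\[
|x|^2=\sum_v\|v(N_+,X_+)x\|^2,
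\]
summed over all words including the empty one, defines an equivalent Hilbert norm. For this norm, $N_+$ and $X_+$ are contractions. For $\theta>0$, put
\[
q_m(x)=q_0(X^mx)+\theta|x|^2\qquad(x\in\HH_m,\ m\geq1).
\]
These forms are equivalent to $\|x\|^2$ uniformly in $m$, and $q_{m-1}(Xx)\leq q_m(x)$. For $x\in\HH_m$ with $m\geq0$, we have $X^{m+1}Nx=XNX^mx$, so
\[
q_{m+1}(Nx)\leq(R^{-1}+\tau)^2q_0(X^mx)+\theta|Nx|^2\leq\rho^2q_m(x).
\]
The last inequality is immediate for $m\geq1$, and holds for $m=0$ when $\theta$ is small.

Apply the same construction to $N^*,X^*$, with the grading reversed and the dual norm of $q_0$ on $\HH_0$. This is allowed because $X^*N^*=(NX)^*$ has norm at most $R^{-1}+\tau$ there. Taking dual norms again gives forms $q_m$ for $m<0$. The sum $q=\bigoplus_mq_m$ defines an equivalent Hilbert norm on $\ell_2(\Lambda)$, with
\[
\|N\|_q\leq\rho,\qquad\|X\|_q\leq1 .
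\]

\emph{Step 4: a finite change of basis.}
For finite $F\subset\Lambda$ with $P=1_FP1_F$, set
\[
q_F(x)=q(1_Fx)+\|(I-1_F)x\|^2 .
\]
These forms are equivalent to $\|x\|^2$ uniformly in $F$. Moreover, $\|1_FN1_F\|_{q_F}\leq\|1_FN1_F\|_q$ and $1_FN1_F\to N$ in norm as $F$ increases; the same holds for $X$. Hence $\|N\|_{q_F}\|X\|_{q_F}<1+2\eps$ for large $F$.

For $q_F$, the spaces $\HH_m$ are mutually orthogonal and $P$ is an orthogonal projection. Choose $q_F$-orthonormal bases of the spaces $1_F\HH_m$, one of which contains $e$. They give an invertible matrix $S$ of degree zero, with $S-I$ finitely supported, such that $\|Sx\|^2=q_F(x)$ and $SPS^{-1}$ is a diagonal matrix unit. Call its index $o$.

Each $S^{-1}E_{\alpha\beta}S$ is a finite combination of matrix units of degree $\deg\alpha-\deg\beta$. Taking the same combinations of the solutions and conjugating by $S$, we obtain a compact model with shift $SNS^{-1}$. In it we may take $Y^{oo}=\frac12SXS^{-1}$, which gives the required bound.
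\end{proof}

\section{Main Results}

We start with the converse in Theorem~\ref{thm:main}. It uses the following form of the stability criterion of Hjelmborg and R\o rdam.

\begin{theorem}[{\cite[Theorem~2.1 and Proposition~2.2]{HR}}]\label{thm:HR}
Let $\cA$ be a $\sigma$-unital $C^*$-algebra. Suppose that, whenever $H,E\in\cA$ are positive with $EH=H$ and $\delta>0$, there is $Z\in\cA$ with $HZ=0$ and $\|Z^*Z-H\|<\delta$. Then $\cA$ is stable.
\end{theorem}

\begin{proposition}\label{prop:converse}
Let $\cA$ be a $\sigma$-unital $C^*$-algebra in which \eqref{eq:main} can be solved for every positive $T$ and every $\eps>0$. Then $\cA$ is stable.
\end{proposition}

\begin{proof}
Let $H,E\geq0$ satisfy $EH=H$. Replacing $E$ by $\min\{E,1\}$, we may assume $\|E\|\leq1$. After rescaling the factors, the hypothesis gives
\[
2E^{1/n}=[A_n,B_n],\qquad\|A_n\|,\|B_n\|\leq1+1/n .
\]
Let $A,B,T$ be the classes of $(A_n),(B_n),(E^{1/n})$ in $\ell_\infty(\cA)/c_0(\cA)$, and represent this algebra faithfully on a Hilbert space. Then $A,B$ are contractions, $[A,B]=2T\geq0$, and $TE=ET=E$.

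Let $\xi$ be a unit vector with $T\xi=\xi$. The identity $AB\xi-BA\xi=2\xi$ forces $AB\xi=\xi$. Hence $\zeta=B\xi$ is a unit vector, $B^*B\xi=\xi$, and $BA\zeta=\zeta$. It follows that
\[
0\leq2\ip{T\zeta}\zeta=\operatorname{Re}\ip{AB\zeta}\zeta-1\leq0 .
\]
Thus $T\zeta=0$, and so $E\zeta=0$. Since $T$ fixes the range of $H^{1/2}$, we conclude that
\[
B^*BH^{1/2}=H^{1/2},\qquad EBH^{1/2}=0 .
\]
The elements $Z_n=(1-E)B_nH^{1/2}\in\cA$ therefore satisfy $\|Z_n^*Z_n-H\|\to0$. They also satisfy $HZ_n=0$, so Theorem~\ref{thm:HR} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cA$ be stable, and identify it with $\KK\otimes\cA$. We may assume $\|T\|=1$. Take the model of Proposition~\ref{prop:sharp}, and let $\delta>0$. Lemma~\ref{lem:regroup}, with $a_{\alpha\beta}=\|Y^{\alpha\beta}\|$, puts us in situation (a) with
\[
\sum_{\alpha,\beta}\|Y^{\alpha\beta}\|\,\|T_{\alpha\beta}\|\leq\|Y^{oo}\|+\delta .
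\]
Proposition~\ref{prop:coeff} gives $T=[A,B]$ with
\[
\|A\|\,\|B\|\leq\|N\|\bigl(\|Y^{oo}\|+2\delta\bigr).
\]
For small $\delta$, this is less than $\frac12+\eps$. The converse is Proposition~\ref{prop:converse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
The case of one variable is trivial. Otherwise, take a compact model for the polynomial from Proposition~\ref{prop:compact}, and let $T\in\cA$.

In case (1), identify $\cA$ with $\KK\otimes\cA$. In cases (2) and (3), identify the underlying space $\cX$ with $\ell_p(\cX)$, using Lemma~\ref{lem:one} in case (3). In each case $P_nTP_n\to T$. By Lemma~\ref{lem:regroup}, we can regroup the coordinates so that
\[
\sum_{\alpha,\beta}\sn{Y^{\alpha\beta}}\|T_{\alpha\beta}\|<\infty .
\]
In case (1) we are in situation (a). In the other cases, the coefficient algebra is $\KK(\ell_p(\cX))\cong\KK(\cX)$, and $\cX^*$ has the bounded approximation property. This property implies that $\KK(\cX)$ has a bounded two-sided approximate identity \cite{GW}, so we are in situation (b). Proposition~\ref{prop:coeff} now shows that $T$ is a value of the polynomial.

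Finally, $\ell_p$ and $L_p[0,1]$ are isomorphic to their own $\ell_p$-sums, and $c_0$ and $C[0,1]$ to their own $c_0$-sums. The duals of all these spaces have the metric approximation property.
\end{proof}

For exact algebras that absorb the Jiang--Su algebra $\mathcal Z$, the characterization of stability needs no norm condition.

\begin{corollary}
Let $\cA$ be a separable exact $C^*$-algebra with $\cA\cong\cA\otimes\mathcal Z$. The following are equivalent:
\begin{enumerate}
\item every element of $\cA$ is a commutator in $\cA$;
\item $\cA$ has no nonzero bounded trace and no nonzero unital quotient;
\item $\cA$ is stable.
\end{enumerate}
\end{corollary}

\begin{proof}
The implication (1)$\Rightarrow$(2) was noted in the introduction, and (3)$\Rightarrow$(1) is Theorem~\ref{thm:main}. The Cuntz semigroup of $\cA$ is almost unperforated \cite{Rordam}. By \cite[Theorem~3.6]{HRW}, a separable $C^*$-algebra with this property is stable if it has no nonzero bounded $2$-quasitrace and no nonzero unital quotient. Bounded $2$-quasitraces on exact algebras are traces \cite{Haagerup,BlK}, so (2)$\Rightarrow$(3).
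\end{proof}

\begin{thebibliography}{99}
\bibitem{Anderson} J. Anderson, \emph{Commutators of compact operators}, J. Reine Angew. Math. \textbf{291} (1977), 128--132.
\bibitem{Apostol} C. Apostol, \emph{Commutators on $l^p$-spaces}, Rev. Roumaine Math. Pures Appl. \textbf{17} (1972), 1513--1534.
\bibitem{ALK} \emph{Asymptotic L'vov--Kaplansky conjecture}, preprint, arXiv:2612.07291.
\bibitem{BlK} E. Blanchard and E. Kirchberg, \emph{Non-simple purely infinite $C^*$-algebras: the Hausdorff case}, J. Funct. Anal. \textbf{207} (2004), 461--513.
\bibitem{BK} M. Bre\v sar and I. Klep, \emph{A note on values of noncommutative polynomials}, Proc. Amer. Math. Soc. \textbf{138} (2010), 2375--2379.
\bibitem{BHP} A. Brown, P. R. Halmos and C. Pearcy, \emph{Commutators of operators on Hilbert space}, Canad. J. Math. \textbf{17} (1965), 695--708.
\bibitem{BP} A. Brown and C. Pearcy, \emph{Structure of commutators of operators}, Ann. of Math. (2) \textbf{82} (1965), 112--127.
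\bibitem{CM} L. Cui and M. Ma, \emph{Single commutators in $C^*$-algebras}, arXiv:2609.14585.
\bibitem{Dosev} D. Dosev, \emph{Commutators on $\ell_1$}, J. Funct. Anal. \textbf{256} (2009), 3490--3509.
\bibitem{DS} N. Dunford and J. T. Schwartz, \emph{Linear Operators, Part III}, Wiley, 1971.
\bibitem{Fack} T. Fack, \emph{Finite sums of commutators in $C^*$-algebras}, Ann. Inst. Fourier \textbf{32} (1982), 129--137.
\bibitem{GW} N. Gr\o nb\ae k and G. A. Willis, \emph{Approximate identities in Banach algebras of compact operators}, Canad. Math. Bull. \textbf{36} (1993), 45--53.
\bibitem{Haagerup} U. Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014), 67--92.
\bibitem{HRW} I. Hirshberg, M. R\o rdam and W. Winter, \emph{$C_0(X)$-algebras, stability and strongly self-absorbing $C^*$-algebras}, Math. Ann. \textbf{339} (2007), 695--732.
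\bibitem{HR} J. v. B. Hjelmborg and M. R\o rdam, \emph{On stability of $C^*$-algebras}, J. Funct. Anal. \textbf{155} (1998), 153--170.
\bibitem{Liu} Z. Liu, \emph{Every compact operator is a commutator of compact operators}, arXiv:2609.20672.
\bibitem{LY} Z. Liu and S. Yang, \emph{Single commutators in Schatten ideals}, arXiv:2610.27024.
\bibitem{PT} C. Pearcy and D. Topping, \emph{On commutators in ideals of compact operators}, Michigan Math. J. \textbf{18} (1971), 247--252.
\bibitem{Rordam} M. R\o rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing $C^*$-algebras}, Internat. J. Math. \textbf{15} (2004), 1065--1084.
\bibitem{Rota} G.-C. Rota, \emph{On models for linear operators}, Comm. Pure Appl. Math. \textbf{13} (1960), 469--472.
\bibitem{SWZ} H. Shen, J. Wang and L. Zhi, \emph{A dimension-independent commutator bound}, arXiv:2609.09938.
\bibitem{Sinclair} A. M. Sinclair, \emph{Continuous Semigroups in Banach Algebras}, London Math. Soc. Lecture Note Ser. 63, Cambridge Univ. Press, 1982.
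\bibitem{Vitas} D. Vitas, \emph{Multilinear polynomials are surjective on algebras with surjective inner derivations}, J. Algebra \textbf{565} (2021), 255--281.
\end{thebibliography}

\end{document}
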